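\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mthm}{Theorem}
\renewcommand\themthm{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\fr}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\rr}{\mathfrak r}
\newcommand{\nn}{\mathfrak n}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ee}{\mathfrak e}
\newcommand{\ii}{\mathfrak i}
\newcommand{\pp}{\mathfrak p}
\newcommand{\uu}{\mathfrak u}
\newcommand{\vv}{\mathfrak v}
\newcommand{\ww}{\mathfrak w}
\newcommand{\dd}{\mathfrak d}
\newcommand{\oo}{\mathfrak o}
\newcommand{\slt}{\mathfrak{sl}_2(\RR)}
\newcommand{\aff}{\mathfrak{aff}(\RR)}
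\newcommand{\cE}{\mathcal E}
\newcommand{\met}{\langle\cdot,\cdot\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Isometry Lie algebras in index two]{Isometry Lie algebras of closed pseudo-Riemannian manifolds of index two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lie algebras of Killing fields on closed smooth pseudo-Riemannian manifolds of signature $(2,n)$, with no assumption on the orbits. We show that every such algebra belongs to an explicit list and embeds in a Lie algebra with an invariant scalar product of index two. Conversely, every algebra on the list occurs, possibly after an arbitrarily small change of its rotation parameters. An algebraic, nilpotent or non-amenable Lie algebra occurs if and only if it embeds in the Lie algebra of a group which has a bi-invariant metric of index two and a cocompact lattice. This extends the Lorentzian classification of Adams, Stuck and Zeghib to the next signature. Unlike its Lorentzian counterpart, the result fails for manifolds which merely have finite volume.
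\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Which connected Lie groups act isometrically on a closed pseudo-Riemannian manifold of given index? Here the \emph{index} is the dimension of a maximal totally isotropic subspace of a tangent space.

There is an algebraic source of examples. Let $Q$ be a Lie group with a bi-invariant metric and a cocompact lattice $\Gamma$. Then every Lie subgroup of $Q$ acts isometrically on $Q/\Gamma$. In index one, this source accounts for all Lie algebras. Following Zimmer's theorem on simple groups \cite{Zi}, Adams and Stuck \cite{AS} and Zeghib \cite{Ze1,Ze2} proved that a Lie algebra of Killing fields on a closed Lorentzian manifold is the product of a compact algebra and at most one of the following: $\slt$, $\aff$, a Heisenberg algebra, or an oscillator algebra with rational parameters. Zeghib's theorem also covers manifolds of finite volume.

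In higher index, actions of simple groups were studied by Gromov \cite{Gr} and Quiroga-Barranco \cite{Qu}, among others. For general groups, the closest results concern transitive actions. Baues and Globke \cite{BG} treated solvable groups. Baues, Globke and Zeghib \cite{BGZ} proved strong invariance properties of the bilinear forms which the metric induces on a Killing algebra $\g$. They classified $\g$ in index two under the hypothesis that the kernel of such a form contains no non-trivial ideal, which holds for transitive actions. The Lie algebras with an invariant scalar product of index two were determined by Baum, Kath and Olbrich \cite{BK,KO}, and their lattices were studied by Kath \cite{Ka}.

Without transitivity, whole ideals of $\g$ can be orthogonal to $\g$ at every point, and the induced forms no longer control the bracket. For example, they do not exclude the Euclidean algebra of the plane or the filiform algebra of dimension four. We shall see that neither acts in index two, for geometric reasons.

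\subsection{Main results and structure of the paper}

We say that a real Lie algebra \emph{occurs} if it is isomorphic to a Lie algebra of Killing fields on a closed connected smooth pseudo-Riemannian manifold of index two. The algebras $\oo_1(\alpha)$, $\oo_2(\alpha)$, $\oo_2^+(\alpha)$ and $\oo^{\rm h}(\alpha)$ below are the oscillator algebras recalled in Section \ref{sec:solv}. The parameter $\alpha$ lists their rotation weights.

\begin{mthm}\label{A}
If $\g$ occurs, then
\[
\g=\fr k\times\slt^j\times\rr,\qquad 0\le j\le2,
\]
where $\fr k$ is semisimple of compact type, $\rr$ is solvable, and one of the following holds:
\begin{enumerate}
\item[(I)] $[\rr,\rr]$ is a direct sum of at most $2-j$ one-dimensional ideals of $\rr$.
\item[(II)] $\rr$ is the product of an abelian algebra with $\oo_1(\alpha)$, and $j\le1$, or with one of $\oo_2(\alpha)$, $\oo_2^+(\alpha)$, $\oo^{\rm h}(\alpha)$, and $j=0$.
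\item[(III)] $j=0$, and $\rr$ has a one-dimensional ideal whose quotient is the product of an abelian algebra with $\oo_1(\alpha)$.
\end{enumerate}
\end{mthm}

\begin{mthm}\label{B}
Every Lie algebra listed in Theorem \ref{A} embeds in a Lie algebra with an invariant scalar product of index two.
\end{mthm}

Call $\g$ \emph{standard} if it embeds in the Lie algebra of a group with a bi-invariant metric of index two and a cocompact lattice. Standard algebras occur. The next result shows that no family can be removed from Theorem \ref{A}.

\begin{mthm}\label{C}
Let $\g$ be listed in Theorem \ref{A}.
\begin{enumerate}
\item In case {\rm(I)}, $\g$ is standard.
\item If $\g$ involves $\oo_1(\alpha)$, $\oo_2(\alpha)$ or $\oo_2^+(\alpha)$, then $\g$ is standard whenever $\alpha$ generates a discrete group.
\item If $\g$ involves $\oo^{\rm h}(\alpha)$, then $\g$ is standard when $\alpha$ is empty, and for a dense set of $\alpha$ of any given length.
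\end{enumerate}
\end{mthm}

\begin{mcor}\label{D}
Suppose that $\g$ is the Lie algebra of a real linear algebraic group, or that the weights of its radical are real, or that its Levi factor is not of compact type. Then $\g$ occurs if and only if it is standard.
\end{mcor}

For instance, a nilpotent Lie algebra occurs if and only if it is at most two-step with derived algebra of dimension at most two, or is the product of an abelian algebra with the free three-step nilpotent algebra on two generators.

We leave one arithmetic question open: for amenable $\g$, we do not determine exactly which irrational parameters $\alpha$ occur. Some do, through Salem numbers, so the rationality condition of the Lorentzian theorem does not carry over (Example \ref{ex:salem}).

Sections \ref{sec:killing} and \ref{sec:solv} collect known results. Section \ref{sec:iso} studies totally isotropic spaces of Killing fields and splits off the Levi factor. The main work is in Section \ref{sec:obs}, which establishes three obstructions. The first comes from Gromov's local centralizer and the second from averaging the derivative cocycle. The third is global, and uses a Poincar\'e inequality on the fibres of a map to the projective plane. Theorem \ref{A} is proved in Section \ref{sec:class} and the remaining results in Section \ref{sec:models}. Section \ref{sec:ex} contains a flat manifold of finite volume and index two whose isometry algebra violates Theorems \ref{A} and \ref{B}.

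\subsection*{Notations and conventions}
Until Section \ref{sec:ex}, $M$ is closed, connected and of index two. Its metric $\met$ is taken to have two negative directions. For a space $\ee$ of vector fields, $\ee(x)\subseteq T_xM$ is its space of values and $\ee_x$ is the subspace of fields vanishing at $x$. For vector fields, $X\perp Y$ means orthogonality at every point.

A \emph{null plane} is a totally isotropic plane $N\subseteq T_xM$. The quotient $N^\perp/N$ is positive definite. We identify $e\wedge f$ with the skew map $\xi\mapsto\langle e,\xi\rangle f-\langle f,\xi\rangle e$. Then $\uu=N\wedge N^\perp$ consists of the skew maps which kill $N$ and send $N^\perp$ into $N$. Those which kill $N^\perp$ form the line $\Lambda^2N$.

\section{Killing fields on closed manifolds}\label{sec:killing}

For a Killing field $X$, put $A_X=\nabla X$. This is a field of skew maps, and $X$ is determined by its $1$-jet $(X(x),A_X(x))$ at any point. For Killing fields $X,Y$,
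\begin{equation}\label{eq:bracket}
[X,Y]=A_YX-A_XY,\qquad 2A_YX=[X,Y]-\operatorname{grad}\langle X,Y\rangle .
\end{equation}
If a Killing field $B$ vanishes at $x$, then at $x$
\begin{equation}\label{eq:zero}
[B,Y]=-A_BY,\qquad A_{[B,Y]}=-[A_B,A_Y],\qquad \nabla A_B=0 .
\end{equation}
The Lie group $\Iso(M)$ acts properly on the frame bundle \cite{Ko}. So a set of isometries whose derivatives are bounded at one point is relatively compact.

Let $\g$ be a Lie algebra of Killing fields on $M$. Each $x\in M$ defines a symmetric bilinear form $\met_x$ on $\g$.

\begin{thm}[{\cite[Theorem A and Corollary 2.2]{BGZ}}]\label{thm:inv}
If $X$ lies in the solvable radical of $\g$ or in a simple subalgebra of non-compact type, then $\ad X$ is skew for $\met_x$, for every $x\in M$.
\end{thm}

We also use the local form of Gromov's centralizer theorem \cite[5.2.A]{Gr}, which builds on Zimmer's embedding theorem \cite{Zi}. Since our metrics are only smooth, we recall the argument.

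\begin{lem}\label{lem:gromov}
There is a non-empty connected open set $U\subseteq M$ with the following property. Let $Z\in\g$ with $\ad Z$ nilpotent. For almost every $y\in U$ there is a Killing field $B$ on $U$ such that $B(y)=0$, $A_B(y)$ is nilpotent, and $Z+B$ commutes with $\g$.
\end{lem}

\begin{proof}
By the integrability theorem for Killing generators (\cite{No}, \cite[1.6]{Gr}, \cite[Theorem 2]{Pe}), we can choose $U$ so that, for $y\in U$, every skew map of $T_yM$ which annihilates the curvature tensor and all its covariant derivatives equals $A_B(y)$ for a Killing field $B$ on $U$ vanishing at $y$.

In an orthonormal frame at $y$, record the curvature, its first $k$ derivatives, and the $1$-jets of the elements of $\g$. The group $\mathrm O(2,n)\times\exp(\RR\ad Z)$ acts algebraically on such data, and the flow of $Z$ changes them through the second factor. Algebraic orbits are locally closed, so on each ergodic component of the flow the data lie in one orbit. The $\mathrm O(2,n)$-orbits inside it form a point or a copy of $\RR$. The latter has no finite invariant measure.

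So for almost every $y$ and all $k$, the stabilizer of the data maps onto the second factor. These stabilizers are algebraic and are independent of $k$ for large $k$. By the Jordan decomposition, $\ad Z$ lifts to a nilpotent element of their Lie algebra. This yields $B$, with $A_B(y)$ nilpotent, such that $[B,X]$ and $-[Z,X]$ have the same $1$-jet at $y$ for all $X\in\g$.
\end{proof}

\section{Solvable metric Lie algebras of small index}\label{sec:solv}

Let $\dd=\RR^k$, where $k\in\{1,2\}$, and let $\alpha=(\alpha_1,\dots,\alpha_m)$ be non-zero elements of $\dd^*$. Let $X_i,Y_i$ be a real orthonormal basis of $\CC^m$. The algebra $\oo_k(\alpha)=\dd\oplus\CC^m\oplus\dd^*$ has the non-zero brackets
\[
[D,X_i]=\alpha_i(D)Y_i,\qquad [D,Y_i]=-\alpha_i(D)X_i,\qquad [X_i,Y_i]=\alpha_i\qquad(D\in\dd).
\]
The Euclidean product on $\CC^m$ and the pairing of $\dd$ with $\dd^*$ define an invariant scalar product of index $k$.

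The algebra $\oo_2^+(\alpha)$ is obtained from $\oo_2(\alpha)$ by adding a unit vector $W$ and setting, for a basis $D_1,D_2$ of $\dd$,
\[
[D_1,D_2]=W,\qquad [D_1,W]=-D_2^*,\qquad [D_2,W]=D_1^* .
\]
The algebra $\oo^{\rm h}(\alpha)$ is obtained from $\oo_1(\alpha)$, with $\dd=\RR D$, by adding null vectors $P,Q$ with $\langle P,Q\rangle=1$ and setting
\[
[D,P]=P,\qquad [D,Q]=-Q,\qquad [P,Q]=D^* .
\]
Both have index two, and for both we allow $m=0$.

\begin{thm}[{\cite{Me,BK,KO}, see also \cite[Section 4]{BGZ}}]\label{thm:KO}
Let $\rr$ be a solvable Lie algebra with an invariant scalar product of index $\ell\le2$. If $\ell=0$, then $\rr$ is abelian. Otherwise $\rr$ is abelian, or is the product of an abelian algebra with $\oo_1(\alpha)$ or, if $\ell=2$, with one of $\oo_2(\alpha)$, $\oo_2^+(\alpha)$, $\oo^{\rm h}(\alpha)$.
\end{thm}

\section{Totally isotropic spaces of Killing fields}\label{sec:iso}

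\begin{lem}\label{lem:iso}
Let $\ee$ be a vector space of Killing fields on a connected open set $U\subseteq M$, with $\ee\perp\ee$. Let $x\in U$.
\begin{enumerate}
\item If $0\ne Z\in\ee_x$, then $A_Z(x)$ spans $\Lambda^2N$ for a null plane $N$. Every vector field $Y\perp Z$ has $Y(x)\in N^\perp$.
\item $\dim\ee_x\le1$, and so $\dim\ee\le3$. If $\dim\ee\ge2$, there is a null plane at $x$ which is orthogonal to all vector fields $Y\perp\ee$.
\item A Killing field $D\perp\ee$ which normalizes $\ee$ also normalizes $\ee_x$.
\item Let $U=M$. Either no non-zero element of $\ee$ has a zero, or every element has one. In the second case, every $D$ as in {\rm(3)} acts on $\ee$ by a scalar.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The second derivative of $\langle Z,Z\rangle=0$ at $x$ shows that the image $N$ of $A_Z(x)$ is totally isotropic. A non-zero skew map has rank at least two, so $N$ is a null plane. The derivative of $\langle Y,Z\rangle=0$ gives $Y(x)\perp N$.

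(2) Two independent elements of $\ee_x$ would give a pencil of decomposable bivectors, all representing null planes. Such a pencil is spanned by $e\wedge f$ and $e\wedge f'$, and then $e,f,f'$ span a totally isotropic space of dimension three. This is impossible. For the last assertion take the plane from (1) if $\ee_x\ne0$, and $\ee(x)$ otherwise.

(3) For $Z\in\ee_x$ we have $[Z,D](x)=-A_ZD(x)=0$ by (1).

(4) The elements with a zero form a closed subset of $\PP(\ee)$, since $M$ is compact. We show that it is open. Let $Z(x)=0$, and choose fields $\xi_1,\xi_2$ which pair non-degenerately with $N$ at $x$. The map $(\langle Z,\xi_1\rangle,\langle Z,\xi_2\rangle)$ is a submersion at $x$. So for $Z'\in\ee$ near $Z$ there is $y$ near $x$ with $Z'(y)\perp\xi_1(y),\xi_2(y)$. As $\langle Z',Z'\rangle=0$ identically, $Z'(y)$ is also orthogonal to the image of $A_{Z'}(y)$. The four vectors $\xi_i$, $A_{Z'}\xi_i$ span a subspace of signature $(2,2)$ at $y$. Its orthogonal complement is definite and contains the null vector $Z'(y)$. Hence $Z'(y)=0$. The last assertion follows from (2) and (3).
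\end{proof}

\begin{prop}\label{prop:levi}
Let $\g$ be a Lie algebra of Killing fields on $M$ with radical $\rr$. Then $\g=\fr k\times\slt^j\times\rr$, with $\fr k$ semisimple of compact type and $j\le2$. The factors $\slt$ are orthogonal to each other and to $\rr$, and $\met_x$ is non-degenerate on them for $x$ in an open dense set.
\end{prop}

\begin{proof}
Let $\fr f$ be a simple ideal of a Levi subalgebra. Suppose first that $\fr f$ is non-compact. By Theorem \ref{thm:inv}, $\met_x$ is zero or non-degenerate on $\fr f$. If it vanished for all $x$ in an open set, Lemma \ref{lem:iso}(2) and (3) would make $\fr f_x$ a one-dimensional ideal of $\fr f$. So it is non-degenerate on an open dense set. The only non-compact simple algebra with an invariant scalar product of index at most two is $\slt$. Hence $\fr f\cong\slt$.

Now let $\fr f$ be arbitrary, and suppose $[\fr f,\rr]\neq0$. Then $\fr f$ acts non-trivially on the nilradical $\nn$. Choose a non-trivial irreducible $\fr f$-module $V$ in the last term of the lower central series of $\nn$ which contains one. Then $[\nn,V]$ is a trivial module. It follows that $[V,V]$ is trivial and that $[[V,V],V]=0$. By Theorem \ref{thm:inv}, $[V,V]$ is totally isotropic, and
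\[
\langle[K,v],w\rangle=\langle K,[v,w]\rangle\qquad(K\in\fr f,\ v,w\in V).
\]
So $\met_x$ is $\fr f$-invariant on $V$, and is zero or non-degenerate there. In the second case the formula embeds $\fr f$ in the dual of $[V,V](x)$, which has dimension at most two. This is impossible. Hence $V\perp V$, and $\dim V\in\{2,3\}$.

We claim that $\fr f\perp V$. If $\fr f$ is non-compact, the pairing of $\fr f$ with $V$ at $x$ is invariant, so it is zero or non-degenerate. If $\fr f$ is compact, then $\fr f\cong\fr{so}_3$ and $V$ is the adjoint module. The identity $\langle K,[v,K]\rangle=0$ then makes the pairing a multiple of the Killing form. In both cases a non-zero pairing would force $\dim V(x)\ge3$. This proves the claim.

If $\dim V=3$, then $\fr f$ acts on $V$ by scalars, by Lemma \ref{lem:iso}(4). If $\dim V=2$, then $\fr f\cong\slt$, and $\fr f(x)$ is semidefinite for all $x$ by Lemma \ref{lem:iso}(2). Both conclusions are false. Thus $[\fr f,\rr]=0$.

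By invariance, a factor $\slt$ is orthogonal to everything that commutes with it. At a generic point each such factor contains a null vector, so $j\le2$.
\end{proof}

\section{Three obstructions}\label{sec:obs}

\subsection{Derivations of a null plane}

\begin{prop}\label{prop:plane}
Let $\g=\RR D\ltimes\ii$ be a Lie algebra of Killing fields on $M$, where $\ii$ is abelian of dimension two and $E=\ad D|_\ii$ is invertible. Then $E$ is diagonalizable over $\RR$.
\end{prop}

\begin{proof}
Suppose not. Theorem \ref{thm:inv} gives $\ii=[\g,\g]\perp\g$. By Lemma \ref{lem:iso}(4), $\ii$ spans a field $N$ of null planes, and we identify $N$ with $\ii$ at each point. By \eqref{eq:bracket}, $A_DN\subseteq N$.

\smallskip
\emph{Step 1: the local centralizer.}
Let $U$ be as in Lemma \ref{lem:gromov}, and let $\cc$ be the algebra of Killing fields on $U$ which commute with $\g$. Take $Z\in\ii$, and $y,B$ as in that lemma. Since $[B,\ii]=0$, the nilpotent map $A_B(y)$ kills $N$. As $N^\perp/N$ is definite, it lies in $\uu$. From $[B,D]=EZ$ we get $A_{EZ}=-[A_B,A_D]\in\uu$ at $y$. By continuity and the invertibility of $E$, we have $A_Z\in\uu$ on $U$ for all $Z\in\ii$.

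For $y\in U$, put
\[
\pp_y=\{X\in\cc\mid X(y)\in N^\perp\},\qquad
\vv_y=\{Y\in\cc\mid Y(y)\in N,\ A_Y(y)\in\uu\}.
\]
For almost every $y$, evaluation maps $\vv_y$ onto $N$. Each $Y\in\vv_y$ is uniquely $Z+B$, with $Z\in\ii$, $B(y)=0$ and $A_B(y)\in\uu$. On $\cc$ we have $\ad Y=\ad B$, which is nilpotent by \eqref{eq:zero}. At $y$,
\begin{equation}\label{eq:YB}
[Y,X]=-A_BX\quad(X\in\cc),\qquad A_BD=-EZ .
\end{equation}
For $X\in\pp_y$ and $Z\in\ii$ we have $A_XZ=A_ZX\in N$ at $y$. So $A_X(y)$ preserves $N$ and $N^\perp$. By \eqref{eq:bracket} and \eqref{eq:zero}, $\pp_y$ is a subalgebra of $\cc$ of codimension at most two, and $\vv_y$ is an ideal of $\pp_y$.

\smallskip
\emph{Step 2: $\vv_y$ meets the radical of $\cc$ trivially.}
Let $\nn$ be the nilradical of $\cc$. It contains all $\ad$-nilpotent elements of the radical. Consider the ideals
\[
\vv'_y=\vv_y\cap\nn,\qquad \ww_y=\{Y\in\nn\mid Y(y)=0,\ A_Y(y)\in\Lambda^2N\}\subseteq\vv_y'
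\]
of $\pp_y$. On some open subset of $U$ they have constant dimension, and so form smooth subbundles of the trivial bundle with fibre $\nn$. Fix $y$ in that subset with $\vv_y(y)=N$, and drop the index $y$.

Suppose $\vv'\ne\ww$. By Engel's theorem there is $Y=Z+B\in\vv'\setminus\ww$ with $[\nn\cap\pp,Y]\subseteq\ww$. Extend $Y$ to a section $z\mapsto Y^z\in\vv'_z$, and let $\dot Y\in\nn$ be its derivative along $\xi\in T_yM$. There are $Z^z\in\ii$ with $Y^z(z)=Z^z(z)$. Differentiating this relation gives
\[
\dot Y(y)\equiv-A_B\xi\pmod N .
\]
Hence $\dot Y\in\nn\cap\pp$, and $0=[Y,\dot Y](y)=A_B^2\xi$. So the image of $A_B$ is a totally isotropic subspace of $N^\perp$, and therefore lies in $N$. This means $A_B\in\Lambda^2N$. Now \eqref{eq:YB} gives $EZ=0$. Thus $Z=0$ and $Y\in\ww$, a contradiction. So $\vv'=\ww$.

Suppose next that $0\ne Y\in\ww$, and extend $Y$ to a section $Y^z\in\ww_z$. Then $\dot Y(y)=-A_Y\xi\in N$, and this is non-zero for suitable $\xi$. For a basis $Z_1,Z_2$ of $\ii$, the map $A_{Y^z}(z)$ is a multiple of $Z_1\wedge Z_2$. We differentiate this relation, using $\nabla A_Y=0$ at $y$ and $\nabla_\xi Z_i\in N^\perp$, and find $A_{\dot Y}(y)\in\uu$. So $\dot Y\in\vv'\setminus\ww$, again a contradiction. Hence $\vv'=0$.

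\smallskip
\emph{Step 3: a parabolic subalgebra.}
Denote by a bar the images in the semisimple quotient $\bar\cc$ of $\cc$ by its radical. The ideal $\bar\vv$ of $\bar\pp$ consists of nilpotent elements, so it is orthogonal to $\bar\pp$ for the Killing form. By Step 2,
\[
2\le\dim\vv=\dim\bar\vv\le\codim\bar\pp\le\codim\pp\le2 .
\]
Equality holds throughout. Thus evaluation identifies $\vv$ with $N$, and $\cc(y)+N^\perp=T_yM$. Moreover $\pp$ contains the radical, which therefore commutes with $\vv$, and $\bar\vv$ is the full orthogonal space of $\bar\pp$.

A subalgebra of a semisimple Lie algebra whose orthogonal space is a subalgebra of nilpotent elements is parabolic \cite[VIII, \S10, Theorem 1]{Bo}. So $\bar\pp$ is parabolic, with nilradical $\bar\vv$ of dimension two. The complex flag varieties of dimension two are $\PP^1\times\PP^1$ and $\PP^2$. Hence the ideal of $\bar\cc$ generated by $\bar\vv$ is
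\[
\slt\times\slt,\qquad \fr{sl}_2(\CC),\qquad\text{or}\qquad\fr{sl}_3(\RR).
\]
Accordingly, the image $\fr t$ of $\pp$ in $\fr{gl}(\vv)=\fr{gl}(N)$ is the algebra of diagonal matrices, or $\CC$, or $\fr{gl}_2(\RR)$.

\smallskip
\emph{Step 4: positivity.}
Write the elements of $\vv$ as $Y_Z=Z+B_Z$. Define
\[
T:N^\perp/N\to\fr{gl}(N),\qquad T(\zeta)Z=A_{B_Z}\zeta .
\]
By \eqref{eq:YB}, an element $X\in\pp$ acts on $\vv$ by $T(X(y))$. Since $\cc(y)+N^\perp=T_yM$, the same formula shows that the image of $A_{B_Z}$ lies in $\pp(y)$. So $T$ vanishes on the orthogonal complement of $\pp(y)/N$, and the image of $T$ is exactly $\fr t$. In particular $E=-T(D(y))\in\fr t$. This excludes the first case.

By \eqref{eq:YB}, $\vv$ is abelian, so $B_{Z_1}$ and $B_{Z_2}$ commute. Let $\xi_1,\xi_2$ be vectors with $\langle\xi_i,Z_j\rangle=\delta_{ij}$, and let $(e_a)$ be an orthonormal basis of $N^\perp/N$. Then
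\[
0=\langle[A_{B_{Z_1}},A_{B_{Z_2}}]\xi_1,\xi_2\rangle=\sum_a\det T(e_a).
\]
Non-zero elements of $\CC\subseteq\fr{gl}_2(\RR)$ have positive determinant. This excludes the second case.

In the third case, for $Z\ne0$, the map $A_{B_Z}$ sends $N^\perp/N$ onto $\fr tZ=N$. Up to sign, $A_{B_Z}^2$ is the composite of this map with its adjoint. As $N^\perp/N$ is definite, $A_{B_Z}^2$ has rank two. On the other hand, $(\ad Y_Z)^2$ maps $\cc$ into $\vv$ and has rank one, because $\bar Y_Z$ is a matrix of rank one in $\fr{sl}_3(\RR)$. By \eqref{eq:YB} and $\cc(y)+N^\perp=T_yM$, the two ranks agree. This is a contradiction.
\end{proof}

\subsection{The filiform algebra}

The next proof passes to the invariant part of a unitary cocycle. This device is familiar from the reduced cohomology of nilpotent groups, see Shalom \cite{Sh}.

\begin{prop}\label{prop:fil}
The Lie algebra $\g$ with basis $X_1,X_2,Z_1,Z_2$ and non-zero brackets $[X_1,X_2]=Z_1$, $[X_1,Z_1]=Z_2$ does not occur.
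\end{prop}

\begin{proof}
Suppose that it acts on $M$, and let $G$ be the simply connected group. Put $\ii=\Span\{Z_1,Z_2\}$ and $\fr a=\RR X_2+\ii$, an abelian ideal. Theorem \ref{thm:inv} gives $\ii\perp\g$. Since $X_1$ is not scalar on $\ii$, Lemma \ref{lem:iso}(4) shows that $\ii$ spans a field $N$ of null planes. The group $G$ acts orthogonally on the real Hilbert space $\mathcal H$ of $L^2$-sections of $N^\perp/N$. Let $\Pi$ be the projection onto the $\exp\fr a$-invariant vectors. It commutes with $G$.

Choose vector fields $\xi_1,\xi_2$ with $\langle\xi_i,Z_j\rangle=\delta_{ij}$. For $X\in\fr a$, the field $[X,\xi_i]$ lies in $N^\perp$ and defines $\eta_i(X)\in\mathcal H$. Put $\bar\eta_i=\Pi\eta_i$. For $X,X'\in\fr a$,
\[
X\langle[X',\xi_1],\xi_2\rangle-X'\langle[X,\xi_1],\xi_2\rangle
=\langle[X',\xi_1],[X,\xi_2]\rangle-\langle[X,\xi_1],[X',\xi_2]\rangle .
\]
The left side has integral zero. Apply this to the averages of the $\xi_i$ over large cubes in $\exp\fr a$, which satisfy the same normalization. The mean ergodic theorem gives
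\begin{equation}\label{eq:cup}
(\bar\eta_1(X'),\bar\eta_2(X))=(\bar\eta_1(X),\bar\eta_2(X')).
\end{equation}

Another choice of $\xi_i$ changes $\eta_i(X)$ by a Lie derivative along $X$, which $\Pi$ annihilates. So $\bar\eta_1,\bar\eta_2$ are the components of a canonical, hence $G$-equivariant, linear map $\fr a\otimes\ii^*\to\mathcal H$. On its image, $G$ acts both unipotently and orthogonally, and so trivially. Invariance under $X_1$ reads
\[
\bar\eta_1([X_1,X])=0,\qquad\bar\eta_2([X_1,X])=\bar\eta_1(X).
\]
Taking $X=X_2$ and $X'=Z_1$ in \eqref{eq:cup}, we obtain $\bar\eta_1(X_2)=0$.

But $X_1$ defines an $\exp\fr a$-invariant element of $\mathcal H$, and
\[
(\bar\eta_1(X_2),X_1)=\int_M\langle[X_2,\xi_1],X_1\rangle=\int_M\langle\xi_1,Z_1\rangle=\operatorname{vol}M\neq0 .\qedhere
\]
\end{proof}

\subsection{Isotropic derived algebras of dimension three}

\begin{prop}\label{prop:three}
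Let $\rr$ be a Lie algebra of Killing fields on $M$ with $[\rr,\rr]\perp\rr$. Then $\dim[\rr,\rr]\le2$.
\end{prop}

\begin{proof}
Otherwise $\ee=[\rr,\rr]$ has dimension three, by Lemma \ref{lem:iso}. Then $\ee_x$ is a line and $N=\ee(x)$ is a null plane for all $x$. Every element of $\ee$ has a zero, and each $X\in\rr$ acts on $\ee$ by a scalar $\chi(X)$. We shall find a non-zero element of $\ee$ whose flow is relatively compact in $\Iso(M)$. This is absurd, because at a zero the derivative of that flow is a non-trivial unipotent one-parameter group.

\smallskip
\emph{Step 1: normalizing the metric.}
Fix a Euclidean structure and an orientation on $\ee$. Define $p:M\to\PP(\ee)$ by $p(x)=\ee_x$, and let $u$ be a local lift of $p$ to the unit sphere. If $(u(x),Z_1,Z_2)$ is a positive orthonormal basis, then Lemma \ref{lem:iso}(1) gives
\[
A_{u(x)}(x)=f(x)\,Z_1(x)\wedge Z_2(x).
\]
Here $f$ is a well-defined smooth function without zeros. Since the field $u(x)$ vanishes at $x$, the field $du(\xi)\in\ee$ has value $-A_{u(x)}\xi$ at $x$. Hence $p$ is a submersion with $\ker dp=N^\perp$, and
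\begin{equation}\label{eq:alpha}
\langle Z,\cdot\rangle=f^{-1}\det(u,du,Z)\qquad(Z\in\ee).
\end{equation}
The form $\det(u,du,Z)$ is pulled back from $\PP(\ee)$, and $X\in\rr$ is tangent to the fibres of $p$. The Lie derivative of \eqref{eq:alpha} therefore gives $X\log|f|=-\chi(X)$. As $M$ is compact, $\chi=0$. So $\ee$ is central and $f$ is $\rr$-invariant.

We may thus multiply the metric by $|f|$ and assume $f=\pm1$. Now the forms $\langle Z,\cdot\rangle$ are pull-backs. So are their differentials $2\langle A_Z\cdot,\cdot\rangle$, and therefore
\begin{equation}\label{eq:parallel}
A_Z\in\Lambda^2N\qquad(Z\in\ee).
\end{equation}

\smallskip
\emph{Step 2: a cocycle on a fibre.}
Let $F$ be a component of a fibre of $p$. It is a closed manifold with $TF=N^\perp$, invariant under the simply connected two-step nilpotent group $G$ with Lie algebra $\rr$. Let $u,Z_1,Z_2$ be a basis of $\ee$ with $u|_F=0$. By \eqref{eq:parallel}, the $Z_j$ are parallel along $F$. So $\nabla$ induces a $G$-invariant metric connection on the Euclidean bundle $\cE=N^\perp/N$ over $F$. The frame $Z_1,Z_2$ and the metric of $\cE$ define an invariant volume on $F$.

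Choose sections $\xi_1,\xi_2$ of $TM|_F$ with $\langle\xi_i,Z_j\rangle=\delta_{ij}$ and $\langle\xi_i,\xi_j\rangle=0$. The bundle $S=\Span\{Z_i,\xi_i\}^\perp$ is a complement to $N$ in $TF$. Fix a Riemannian metric on $TM|_F$ which agrees with $\met$ on $S$, and let $\|\cdot\|$ denote supremum norms. For $h\in G$, let $b_i(h)$ be the class of $h_*\xi_i-\xi_i$ in $\cE$. Then $b=(b_1,b_2)$ satisfies
\[
b(hh')=b(h)+h_*b(h'),
\]
and $h_*$ preserves the norm. So $\|b\|$ grows at most linearly along one-parameter subgroups. Since $\exp(t^2[X,Y])$ is the commutator of $\exp tX$ and $\exp tY$, it follows that
\begin{equation}\label{eq:sqrt}
\|b(\exp Z)\|\le C(1+|Z|^{1/2})\qquad(Z\in\ee).
\end{equation}
For $\zeta\in TF$ we have $\langle h_*^{-1}\zeta,\xi_i\rangle=\langle\zeta,\xi_i\rangle+\langle\zeta,b_i(h)\rangle$. Hence
\begin{equation}\label{eq:shear}
h_*^{-1}\zeta=\zeta'+\nu,\qquad \zeta'\in S,\ \nu\in N,\quad |\zeta'|\le C|\zeta|,\quad|\nu|\le C(1+\|b(h)\|)|\zeta| .
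\end{equation}

\smallskip
\emph{Step 3: $b$ is bounded on $\exp\ee$.}
Let $\xi_i'$ be the average of $\exp(s_1Z_1+s_2Z_2)_*\xi_i$ over $0\le s_1,s_2\le L$. It satisfies $\langle\xi_i',Z_j\rangle=\delta_{ij}$. Let $b'$ be the cocycle defined by the $\xi_i'$. It differs from $b$ by a coboundary, so $\|b'(h)-b(h)\|$ is bounded in $h$.

Define $\cE$-valued $1$-forms on $F$ by $\sigma_i(\zeta)=\nabla_\zeta\xi_i'\bmod N$. By \eqref{eq:parallel}, $\sigma_i(Z_j)$ is the class of the Lie derivative of $\xi'_i$ along $Z_j$. Therefore
\[
\|\sigma_i(Z_j)\|\le L^{-1}\|b(\exp LZ_j)\| .
\]
Given $\varepsilon>0$, \eqref{eq:sqrt} lets us choose $L$ so that the right side is at most $\varepsilon$. Since $G$ preserves $\nabla$,
\[
\nabla_\zeta b_i'(h)=h_*\sigma_i(h_*^{-1}\zeta)-\sigma_i(\zeta).
\]
By \eqref{eq:shear},
\begin{equation}\label{eq:grad}
\|\nabla b'(h)\|\le C_\varepsilon+C\varepsilon\|b(h)\|,
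\end{equation}
where $C$ does not depend on $\varepsilon$.

Let $\mathcal P$ be the finite-dimensional space of parallel sections of $\cE$, and let $\Pi$ be the $L^2$-projection onto $\mathcal P$. As $F$ is compact, the Arzel\`a--Ascoli theorem provides $C_0$ such that
\[
\|s-\Pi s\|\le C_0\|\nabla s\|
\]
for all smooth sections $s$. The group $G$ commutes with $\Pi$ and acts orthogonally on $\mathcal P$. A compact connected nilpotent group is abelian, so $\exp\ee$ acts trivially on $\mathcal P$. Thus $Z\mapsto\Pi b'(\exp Z)$ is linear. By \eqref{eq:sqrt} it is zero. For $h\in\exp\ee$, \eqref{eq:grad} now yields
\[
\|b(h)\|\le C'_\varepsilon+C_0C\varepsilon\|b(h)\| .
\]
Taking $\varepsilon$ small shows that $b$ is bounded on $\exp\ee$.

\smallskip
\emph{Step 4: conclusion.}
Fix $x\in F$. For $h\in\exp\ee$, the derivative of $h$ is uniformly bounded on $TF$, by \eqref{eq:shear} and Step 3. Viewing $b_i(h)$ as a section of $S$, write
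\[
h_*\xi_i=\xi_i+b_i(h)+\sum_jc_{ij}Z_j .
\]
As the $h_*\xi_i$ span a null plane, $c_{ij}+c_{ji}=-\langle b_i(h),b_j(h)\rangle$, which is bounded. The flow of $u$ fixes $F$ pointwise, and its derivative there is $1+tA_u$ with $0\ne A_u\in\Lambda^2N$. Composing $h$ with this flow, we can make $c_{12}-c_{21}$ vanish at $hx$.

So for every $Z\in\Span\{Z_1,Z_2\}$ there is $t(Z)$ such that the isometries $\exp(Z+t(Z)u)$ have uniformly bounded derivatives at $x$. They lie in a compact subset of $\Iso(M)$. The closure of $\exp\ee$ in $\Iso(M)$ is the product of a torus and a vector group. The resulting linear map from $\ee$ to the vector group is bounded on an unbounded set, so it has a non-zero kernel. The flows of the elements of this kernel lie in the torus, which is the desired contradiction.
\end{proof}

\section{Classification}\label{sec:class}

Let $\g=\fr k\times\slt^j\times\rr$ be as in Proposition \ref{prop:levi}, and let $\nn$ be the nilradical of $\rr$. Let $\Omega$ be the open dense set on which $\dim\nn_x$ and $\dim\rr_x$ are locally constant and the factors $\slt$ are non-degenerate. It is invariant under the flows of $\rr$.

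\begin{lem}\label{lem:stab}
For $x\in\Omega$, either $\rr_x=0$ or $\langle[\rr,\rr],\rr\rangle_x=0$.
\end{lem}

\begin{proof}
A linear flow with real eigenvalues has no recurrent points on a Grassmannian other than its fixed points. Apply Poincar\'e recurrence to the continuous equivariant map $x\mapsto\rr_x$ on $\Omega$. It shows that $\nn$ normalizes $\rr_x$, so $[\nn,\rr_x]\subseteq\nn_x$. If $\nn_x=0$, then $\rr_x$ centralizes $\nn$. It then lies in $\nn$, and is zero.

Suppose $0\ne X\in\nn_x$. The map $A_X(x)$ kills $\nn(x)$, because $\nn_x$ is an ideal of $\nn$. Its image lies in $\nn(x)$, because the $\nn$-orbits have constant dimension near $x$. Being skew, it has its image in $N=\nn(x)\cap\nn(x)^\perp$. So $N$ is a null plane and $A_X(x)\in\Lambda^2N$. Hence the ideal $\nn_x$ is a line, and lies in the center of $\nn$.

By Proposition \ref{prop:plane}, all elements of $\rr$ have real eigenvalues on the center of $\nn$. A second application of recurrence shows that $\rr$ normalizes $\nn_x$. Thus $A_X(x)$ kills $\rr(x)$, and $\rr(x)\subseteq N^\perp$. So the invariant form $\met_x$ on $\rr$ is semidefinite. The quotient by its kernel is abelian, by Theorem \ref{thm:KO}.
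\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $\ee=[\rr,\rr]$. There are two cases.

\smallskip
\emph{Case 1: $\langle\ee,\rr\rangle_x\ne0$ for some $x$.}
We may take $x\in\Omega$. Then $\rr_x=0$ by Lemma \ref{lem:stab}. Let $\ii$ be the kernel of $\met_x$ on $\rr$. It is an ideal, and $\rr/\ii$ is non-abelian with an invariant scalar product, of index $\ell\ge1$ say. The factors $\slt$ are orthogonal to $\rr$ and each contains a null vector. Therefore
\[
j+\dim\ii+\ell\le2 .
\]
By Theorem \ref{thm:KO}, we are in case (II) if $\ii=0$, and in case (III) otherwise.

\smallskip
\emph{Case 2: $\ee\perp\rr$.}
Proposition \ref{prop:three} gives $\dim\ee\le2$. At a generic point $\ee(x)$ is totally isotropic, orthogonal to the factors $\slt$, and non-zero if $\ee\neq0$. Hence $\ee=0$ if $j=2$. If $j=1$, then $\dim\ee\le1$ by Lemma \ref{lem:iso}(2). It remains to treat $\dim\ee=2$.

In that case $\ee$ is abelian, being nilpotent, and $\rr$ acts on $\ee$ by commuting operators. If all of them are diagonalizable over $\RR$, we are in case (I). Suppose that one of them, $E$, is not. By Proposition \ref{prop:plane}, $E$ is not invertible, so it is nilpotent. Every other operator has the form $a+bE$. Here $a=0$, since otherwise adding a multiple of $E$ would contradict Proposition \ref{prop:plane}. So $X\in\rr$ acts by $\chi(X)E$ for a linear form $\chi\ne0$.

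Choose a basis $Z_1,Z_2$ of $\ee$ with $EZ_1=Z_2$, and write $[X,Y]\equiv\omega(X,Y)Z_1$ modulo $\RR Z_2$. Then $\omega\neq0$, and the Jacobi identity gives $\chi\wedge\omega=0$. Thus $\omega=\chi\wedge\lambda$ for a linear form $\lambda$. Choose $X_1,X_2$ dual to $\chi,\lambda$. Then $X_1$, $X_2$, $[X_1,X_2]$, $Z_2$ span the filiform algebra, contrary to Proposition \ref{prop:fil}.
\end{proof}

\section{Embeddings and compact models}\label{sec:models}

\subsection{Embeddings}

\begin{proof}[Proof of Theorem \ref{B}]
Compact and abelian factors carry definite invariant scalar products, and the index can be raised by adding an abelian factor. Case (II) is therefore immediate.

In case (I), $\rr$ embeds in a product of an abelian algebra and at most $2-j$ algebras whose derived algebra is one-dimensional. Indeed, if $[\rr,\rr]=\ii_1\oplus\ii_2$, use $\rr\to\rr/\ii_1\times\rr/\ii_2$. Up to an abelian factor, an algebra with one-dimensional derived algebra is $\aff$ or a Heisenberg algebra. The former embeds in $\slt$. The latter embeds in $\oo_1(\alpha)$, where all $\alpha_i$ are equal.

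In case (III), let $\ii$ be the given ideal, on which $\rr$ acts by a character $\chi$. Let $\fr h$ be a Cartan subalgebra of $\rr$.

Suppose $\chi\ne0$. The weights of $\rr/\ii$ are purely imaginary, so the generalized weight spaces of $\fr h$ with purely imaginary weight span a subalgebra complementary to $\ii$. Hence $\rr$ embeds in $\aff\times\rr/\ii$, and so in the product of $\slt\times\oo_1(\alpha)$ with an abelian algebra.

Suppose $\chi=0$, and write $\ii=\RR Z_2$. In the Fitting decomposition $\rr=\fr h\oplus V$, the space $V$ is identified with $\CC^m$, and $[\fr h,\fr h]\subseteq\ii$. An element $H\in\fr h$ acts on $V$ by $\delta(H)J$, where $\delta$ is a linear form and $J$ is skew with eigenvalues $\pm\sqrt{-1}\,\lambda_i$, $\lambda_i=\alpha_i(D)$. The space $[V,V]+\ii$ is a plane in $\fr h$, with basis $Z_1,Z_2$ say. It is central, because $\fr h$ acts semisimply on $\Lambda^2V$ and nilpotently on itself. So the bracket on $V$ is $J$-invariant. For a suitable $Z_1$ it has the form
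\[
[v,w]=\langle Jv,w\rangle Z_1+\langle J'v,w\rangle Z_2 ,
\]
where $J'$ is skew and commutes with $J$. We can therefore choose the basis $X_i,Y_i$ of $V$ so that the only brackets among its elements are
\[
[X_i,Y_i]=\lambda_iZ_1+\mu_iZ_2 .
\]

Choose an integer $r>\max|\mu_i|$. Let $\beta$ consist of the forms $\lambda_iD_1^*\pm rD_2^*$, with associated vectors $X_i^\pm,Y_i^\pm$, and of sufficiently many copies of $D_2^*$. These copies span, together with the center $\RR D_2^*$, a Heisenberg subalgebra of $\oo_2(\beta)$. Write $\fr h=\RR Z_1\times\fr h'$ with $Z_2\in\fr h'$. There is an embedding $\varphi$ of $\fr h'$ in the product of that Heisenberg algebra and an abelian algebra $\fr a$, with $\varphi(Z_2)=D_2^*$. Choose $a_i,b_i$ with $a_i^2+b_i^2=1$ and $(a_i^2-b_i^2)r=\mu_i$. Then
\begin{gather*}
Z_1\mapsto D_1^*,\qquad H\mapsto\delta(H)D_1+\varphi(H)\quad(H\in\fr h'),\\
X_i\mapsto a_iX_i^++b_iX_i^-,\qquad Y_i\mapsto a_iY_i^++b_iY_i^-
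\end{gather*}
embeds $\rr$ in $\oo_2(\beta)\times\fr a$.
\end{proof}

\subsection{Lattices}

\begin{proof}[Proof of Theorem \ref{C}]
In the last construction, $\beta$ generates a discrete group if $\alpha$ does. Compact groups, tori and $\mathrm{PSL}_2(\RR)$ have cocompact lattices. So it suffices to find lattices in the oscillator groups. We recall the constructions, and refer to \cite{Ka} for a systematic study.

Let $\alpha$ generate a discrete group. Choose a basis $(D_a)$ of $\dd$ on which all $\alpha_i$ take values in $2\pi\ZZ$. Then the elements $\exp D_a$ act trivially on $\CC^m$. After rescaling the $X_i$, the nilpotent algebra $\CC^m\oplus\dd^*$ has rational structure constants, so its group has a lattice. For $\oo_k(\alpha)$, this lattice and the $\exp D_a$ generate a cocompact lattice.

For $\oo_2^+(\alpha)$, the nilpotent subalgebra $\dd\oplus\RR W\oplus\dd^*$ has a rational basis $D_a$, $[D_1,D_2]$, $cD_a^*$, for some $c>0$. Its group has a lattice projecting into $\ZZ D_1+\ZZ D_2$. Rescale the $X_i$ so that both nilpotent algebras induce the same rational structure on $\dd^*$. The two lattices commute, and their product is a cocompact lattice.

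For $\oo^{\rm h}(\alpha)$, let $t>0$ satisfy $e^t+e^{-t}\in\ZZ$, and suppose $t\alpha_i(D)\in2\pi\ZZ$ for all $i$. Then $\exp tD$ fixes $\CC^m$ and acts on $\Span\{P,Q\}$ by a conjugate of an element of $\mathrm{SL}_2(\ZZ)$. It normalizes a lattice in the Heisenberg nilradical, and together they generate a cocompact lattice. As $t$ can be arbitrarily large, such $\alpha$ are dense.
\end{proof}

For two families, discreteness is also necessary. The argument follows the Lorentzian one in \cite{AS,Ze2}.

\begin{prop}\label{prop:rational}
Let $\g$ be $\slt\times\oo_1(\alpha)$, or $\oo_2(\alpha)$ with $\alpha$ spanning $\dd^*$. If $\g$ occurs, then $\alpha$ generates a discrete group.
\end{prop}

\begin{proof}
The derived algebra of the radical $\rr$ has dimension at least three, so we are in Case 1 of the proof of Theorem \ref{A}. There $\ii=0$. For the first algebra this is because $j=1$, and for the second because the imaginary weights span a plane. So for some $x$ the form $\met_x$ is non-degenerate on $\g$, necessarily of index two.

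The set $K$ of points which induce this same form is compact and invariant. Over $K$, the bundle $TM$ is the orthogonal sum of the trivial bundle $\g$ and a definite bundle. Since $\exp\dd$ acts on $\g$ through a relatively compact group, its derivatives are bounded on $K$. Its closure in $\Iso(M)$ is therefore a torus $T$. This torus normalizes $\rr$ and centralizes the factor $\slt$, if present.

Apply Theorem \ref{A} to $\g+\operatorname{Lie}(T)$. The imaginary parts of the weights of its radical span a space of dimension at most $2-j=\dim\dd$. So the image of $T$ in $\mathrm{GL}(\rr)$ has dimension at most $\dim\dd$, and it equals the image of $\exp\dd$. The latter is thus compact, which means that $\alpha$ generates a discrete group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Let $\g$ occur. We check that Theorem \ref{C} applies.

If $\g$ is algebraic, the weights of $\rr$ are differentials of characters of an algebraic torus, so their imaginary parts generate a discrete group. Moreover, the hyperbolic part of an inner derivation of $\rr$ is inner. This rules out $\oo^{\rm h}(\alpha)$ with $\alpha$ non-empty.

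If the weights are real, then $\g$ is in case (I) or $\alpha$ is empty. If $j\ge1$, then $\g$ is in case (I) or Proposition \ref{prop:rational} applies.
\end{proof}

\section{Further examples}\label{sec:ex}

The first example shows that compactness cannot be replaced by finiteness of the volume in Proposition \ref{prop:three}, or in Theorem \ref{A}.

\begin{example}
Give $\RR^7$ the flat metric
\[
2\,du_1dv_1+2\,du_2dv_2+dx_0^2+dx_1^2+dx_2^2 .
\]
The Killing fields
\[
\partial_{v_1},\quad\partial_{v_2},\quad\partial_{x_1},\quad\partial_{x_2},\quad
\partial_{x_0}+\sum_{i=1}^2(u_i\partial_{x_i}-x_i\partial_{v_i})
\]
span a nilpotent Lie algebra with integral structure constants. Its group acts simply transitively on each slice where $u_1,u_2$ are constant. Let $\Gamma$ be a lattice in this group. The quotient of $\{u_1^2+u_2^2<1\}$ by $\Gamma$ is a flat manifold of index two and finite volume. The Killing fields
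\[
X_0=\partial_{x_0},\qquad X_i=\partial_{x_i}+u_i\partial_{x_0}-x_0\partial_{v_i}\quad(i=1,2)
\]
commute with $\Gamma$ and descend to complete fields on the quotient. Their brackets are
\[
[X_0,X_i]=-\partial_{v_i},\qquad[X_1,X_2]=u_2\partial_{v_1}-u_1\partial_{v_2} .
\]
So they generate the free two-step nilpotent Lie algebra on three generators. Its derived algebra has dimension three and is totally isotropic for every invariant form. Hence it embeds in no Lie algebra with an invariant scalar product of index two, and it acts faithfully by Killing fields on no closed manifold of that index.
\end{example}

The second example, which comes from Kath's lattices \cite{Ka}, shows that Proposition \ref{prop:rational} fails for $\oo_1(\alpha)$ alone.

\begin{example}\label{ex:salem}
Let $\tau$ be a Salem number of degree $2m+2\ge6$. Multiplication by $\tau$ preserves the lattice $\ZZ[\tau]$ and the integral symplectic form $\operatorname{tr}((\tau-\tau^{-1})a\bar b)$, where $\bar\tau=\tau^{-1}$. Over $\RR$, it splits into a hyperbolic plane and $m$ rotations. Let $\theta_i\in(0,2\pi)$ be their angles with respect to the symplectic orientation, and put $\alpha_i(D)=\theta_i/\log\tau$. Then $\exp((\log\tau)D)$ normalizes a lattice in the Heisenberg nilradical, so the group of $\oo^{\rm h}(\alpha)$ has a cocompact lattice. Its subalgebra $\oo_1(\alpha)$ therefore occurs.

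The ratio $\theta_1/\theta_2$ is irrational. Otherwise some positive powers of $e^{\sqrt{-1}\theta_1}$ and $e^{\sqrt{-1}\theta_2}$ would agree. But a Galois automorphism sends the first number to $\tau$ and the second to a number of modulus one. So this Lorentzian oscillator algebra acts on a closed manifold of index two, although by \cite{AS,Ze2} it acts on no closed Lorentzian manifold.
\end{example}

\end{document}
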